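\documentclass[11pt, reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[bookmarks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\I}{\mathrm I}
\newcommand{\II}{\mathrm{II}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\dv}{div}
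\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Non-uniqueness from smooth data on a closed manifold]{Non-uniqueness of energy conserving solutions to the Navier-Stokes equations with smooth data on a closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On the hyperbolic plane, conservation of energy leads to a formulation of the Navier-Stokes equation in which Leray-Hopf solutions are unique. We show that in general it does not give uniqueness, even if the manifold is compact, the data is smooth and there is no force. On a closed manifold of large dimension we construct a continuum of global solutions with the same real analytic data. All of them satisfy the global and the local energy equality, and they are smooth except on one submanifold at one instant.
\end{abstract}
\maketitle

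\tableofcontents

\section{Introduction}
On a Riemannian manifold $(M,g)$, the Navier-Stokes equation without a force reads
\begin{equation}\tag{N-S$_M$}\label{NS}
\begin{split}
\partial_t u+2\Def^*\Def u+\nabla_uu+\dd p&=0,\\
\dv u&=0.
\end{split}
\end{equation}
Here $\Def u=\frac12\mathcal L_ug$ is the deformation tensor, the viscous term is that of Ebin and Marsden \cite{EM}, and vector fields are identified with $1$-forms. After Leray \cite{Leray} and Hopf \cite{Hopf}, a weak solution which lies in $L^\infty_tL^2\cap L^2_tH^1$ on bounded time intervals is called a Leray-Hopf solution if
\begin{equation}\label{EI}
\norm{u(t)}_{L^2}^2+4\int_0^t\norm{\Def u(s)}_{L^2}^2\,\dd s\le\norm{u_0}_{L^2}^2,\qquad t\ge0.
\end{equation}

The basic question about these solutions is whether a smooth initial state determines the motion for all time. If it does not, one can still hope that the motion is determined once equality is required in \eqref{EI}. In this article we give closed manifolds on which both statements are false.

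\subsection{Overview of previous results}
Chan and Czubak \cite{CC13} found infinitely many smooth solutions on the hyperbolic plane which share their data and satisfy \eqref{EI}. In \cite{CC16} they observed that exactly one member of this family conserves energy. They took conservation of energy as a first principle, and built a weak formulation in which the solution exists, conserves energy and is unique. Pierfelice \cite{Pierfelice} recovered uniqueness on a class of surfaces through a condition on the pressure. The examples of \cite{CC13} come from $L^2$ gradients of harmonic functions. They do not extend to higher dimensional hyperbolic spaces \cite{KM}, they do extend to some negatively curved $3$-manifolds \cite{Lichtenfelz}, and they have no analog on a closed manifold.

On $\R^3$, Jia and \v Sver\'ak \cite{JS} proposed to derive non-uniqueness from the instability of a solution with singular data. Albritton, Bru\'e and Colombo \cite{ABC} did this with a singular force, building on the work of Vishik \cite{Vishik}. Without a force, non-uniqueness was shown by Hou, Wang and Yang \cite{HWY} with computer assistance, and by Hou, Qin, Song and Zhang \cite{HQSZ} analytically; see also \cite{CIJP,GYSHA}. In each of these works a singularity is present from the start, in the data or in the force. The non-unique solutions of \cite{BV,CDP} lie outside the Leray-Hopf class.

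\subsection{Why smooth data are different}
By weak-strong uniqueness \cite{Serrin}, Leray-Hopf solutions on a closed manifold cannot separate while a smooth solution exists. So the fluid first has to create a singularity on its own, and then it has to leave that singularity in more than one way.

On $\R^3$, blow-up with a smooth force was reported in \cite{OpenAI}. According to \cite{GYSHA}, Alp\"oge and Buckmaster have announced a computer-assisted proof of blow-up without a force. It is also noted in \cite{GYSHA} that these results do not lead from blow-up to non-uniqueness. We use none of them. We need to know the flow on both sides of the singular time, and for that reason we construct the singularity explicitly.

\subsection{Main results}
We prove the following.

\begin{thm}\label{main}
Let $k\ge4$ be an integer. There exist a closed, connected, real analytic Riemannian manifold $(M,g)$, a closed submanifold $\Sigma$ of positive codimension, a real analytic vector field $u_0$, and pairs $(u^\delta,p^\delta)$ indexed by an interval $|\delta|<\delta_0$, such that
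\begin{itemize}
\item[a)] $u^\delta,p^\delta\in C^k([0,\infty);W^{k,k}(M))$ solve \eqref{NS}, and $u^\delta(0)=u_0$.
\item[b)] $u^\delta$ and $p^\delta$ are $C^\infty$ outside $\Sigma\times\{1\}$.
\item[c)] The $u^\delta$ coincide for $0\le t\le1$. No two of them coincide on an interval $[1,1+\tau]$ with $\tau>0$.
\item[d)] There is an isometry of $M$ which preserves $u_0$ and takes $u^\delta$ to $u^{-\delta}$.
\end{itemize}
\end{thm}

\begin{cor}[Conservation of energy does not restore uniqueness]\label{energy}
Each $u^\delta$ is a Leray-Hopf solution, and satisfies \eqref{EI} with equality for every $t\ge0$. Each also satisfies, in the sense of distributions on $M\times(0,\infty)$, the local energy equality
\begin{equation}\label{LE}
\partial_t\tfrac12|u|^2+\dv\Big(\big(\tfrac12|u|^2+p\big)u-2\Def u(u,\cdot)\Big)+2|\Def u|^2=0.
\end{equation}
\end{cor}

\begin{remark}
Taking products with flat tori gives examples in every sufficiently large dimension. Replacing $u(t)$ by $\nu u(\nu t)$ gives examples for every viscosity $\nu>0$.
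\end{remark}

\begin{remark}
The dimension of $M$ is very large and depends on $k$, and the metric is designed together with the solution. The theorem does not decide the question on $\R^3$ or on $\mathbb H^3$. The proof also uses the specific form of the viscous term in \eqref{NS}, and we make no claim about the equation with the Hodge Laplacian.
\end{remark}

\subsection{Guiding principle of the construction}
Tao \cite{Tao} showed that any quadratic ODE which conserves a positive definite energy embeds in the Euler equation on some closed manifold. He suggested that the freedom to choose the metric might lead to blow-up. From him we take this point of view, the use of extra circles to fix the volume form, and the writing of a conservative nonlinearity as $S(y)y$ with $S$ skew. Our proof has three parts.

\begin{itemize}
\item \textbf{Geometry.} The manifold fibers over a flat torus $\TT^d$. By the Nash embedding theorem, the zeroth order part of the viscous term can be made into any sufficiently large friction. A nilpotent fiber then couples the velocity components by a skew matrix $S(x,t)$, and the friction makes $S$ evolve as we wish.
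\item \textbf{An exact singular solution.} With this freedom, the main constraint left is the pointwise balance of energy. A rapidly oscillating flow on $\TT^d$ moves energy toward a point through the work of the pressure, and it delivers more than a blow-up needs. We write the surplus as a sum of squares and dissipate it, partly in spirals like those of Nash \cite{Nash54}. The resulting solution passes through its singularity and is smooth again afterwards.
\item \textbf{An instability.} One velocity component stretches a further direction of $M$, as in the dynamo of \cite{AZRS}. We arrange that this stretching is faster than any other growth near the solution. As in \cite{JS,Vishik,ABC}, a perturbation can then grow out of zero at the singular time. Its equation is scalar, so positivity takes the place of spectral theory.
\end{itemize}

\subsection{Organization of the article}
Section \ref{geom} reduces \eqref{NS} to a system on $\TT^d$. Section \ref{alg} introduces the functions out of which the singular solution is made, and Section \ref{exist} constructs that solution in five steps. Section \ref{nonu} produces the solutions which branch off from it. Theorem \ref{main} and Corollary \ref{energy} are deduced in Section \ref{proofs}. One computation in a frame is postponed to Appendix \ref{app}.

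\section{The manifold and the reduced equation}\label{geom}
Let $\TT^d=(\R/2\pi\mathbb Z)^d$. Given a vector field $v(x,t)$ on $\TT^d$, we write
\[
\D=\partial_t+v\cdot\nabla-\Delta .
\]
Fix $n\ge2$. Vectors in $\R^n\times\R^{n(n-1)/2}$ are written $U=(U_\I,U_\II)$, with entries $U^A$, the first of which is $U^1$. The second factor is identified with the skew $n\times n$ matrices through their entries above the diagonal.

Let $I(x)$ and $R(x)$ be positive definite symmetric matrices acting on this space. We assume that they are real analytic on $\TT^d$ and that $\det I$ is constant. With the notation $\mu=IU=(\mu_\I,h)$, consider the following system for $v,p,U$ and a scalar $z$, all functions of $(x,t)$:
\begin{align}
\eps(\D v+\nabla p)+v&=\tfrac12\,U\cdot(\nabla I)U,\qquad\dv v=0,\label{R1}\\
(\partial_t+v\cdot\nabla)\mu-\partial_i(I\partial_iU)+RU&=(hU_\I-\eps\Lambda z^2\be_1,\ 0),\label{R2}\\
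\D z&=(\Lambda U^1+q(x))z.\label{R3}
\end{align}
Here $\Lambda=\log\frac{3+\sqrt5}2$, and the $\be_j$ are the standard basis vectors.

\begin{prop}[Reduction]\label{red}
There is $\eps_0>0$, depending only on $d$, $n$ and on bounds for $I,I^{-1},\nabla I,R^{-1}$, with the following property. For $0<\eps<\eps_0$ there are a closed, connected, real analytic Riemannian manifold $M$ fibering over $\TT^d$, pointwise independent analytic vector fields $\partial_i,E_A,E$ on $M$, and an analytic function $q(x)$, such that
\[
u=v^i\partial_i+U^AE_A+zE
\]
and $p$ solve \eqref{NS} wherever \eqref{R1}-\eqref{R3} hold. There is an isometry of $M$ which preserves $x,\partial_i,E_A$ and reverses $E$.
\end{prop}

\begin{proof}
Let $N$ be the quotient of the space with coordinates $\zeta^b$ $(1\le b\le n)$ and $\zeta^{bc}$ $(b<c)$ by the maps
\[
(\zeta^b,\zeta^{bc})\mapsto(\zeta^b+j^b,\ \zeta^{bc}-j^b\zeta^c+j^{bc}),\qquad j^b,j^{bc}\in\mathbb Z.
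\]
This is a closed nilmanifold. It has the coframe $\omega^b=\dd\zeta^b$, $\omega^{bc}=\dd\zeta^{bc}+\zeta^b\dd\zeta^c$, with $\dd\omega^{bc}=\omega^b\wedge\omega^c$. Let $E_A$ be the dual frame, and put
\[
M_0=\TT^d\times N,\qquad g_0=|\dd x|^2+\eps^{-1}I_{AB}(x)\,\omega^A\omega^B.
\]
The quadratic form $Q_I$ of Lemma \ref{frame} is unchanged when $I$ is multiplied by a constant. Hence for small $\eps$
\[
g_1=\eps^{-1}\big(|\dd x|^2+R_{AB}\,\omega^A\omega^B\big)-Q_I-4\Lambda^2(\omega^1)^2
\]
is an analytic Riemannian metric on $M_0$. By Nash \cite{Nash56,Nash66}, a compact analytic Riemannian manifold has an analytic isometric embedding in a Euclidean space. So $g_1=4\sum_{j=1}^r\dd\phi_j^2$ for some analytic functions $\phi_j$ on $M_0$. Set $\phi_0=\Lambda\zeta^1$ and
\[
g=g_0+\sum_{j=0}^r\big(e^{2\phi_j}\dd\alpha_j^2+e^{-2\phi_j}\dd\beta_j^2\big).
\]
For $j\ge1$, $\alpha_j$ and $\beta_j$ range over circles. The pair $(\alpha_0,\beta_0)$ consists of linear coordinates on $\R^2/\mathbb Z^2$ in which the matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ acts by $(\alpha_0,\beta_0)\mapsto(e^{-\Lambda}\alpha_0,e^\Lambda\beta_0)$. We glue by this map when $\zeta^1$ increases by $1$. Then $g$ is a metric on a torus bundle $M$ over $M_0$, and $E=e^{\phi_0}\partial_{\beta_0}$ is a globally defined unit field. The required isometry is $(\alpha_0,\beta_0)\mapsto-(\alpha_0,\beta_0)$.

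Write $u=\tilde u+zE$, and apply Lemma \ref{frame} locally over $M_0$, with the torus as the fiber. Equation \eqref{NS} becomes the following system on $(M_0,g_0)$, together with $\dv\tilde u=0$:
\begin{gather*}
\partial_t\tilde u+2\Def^*\Def\tilde u+\nabla_{\tilde u}\tilde u+4\sum_{j=0}^r\tilde u(\phi_j)\,\dd\phi_j+\dd p=-z^2\dd\phi_0,\\
\partial_tz+\tilde u(z)-\Delta z=\big(\tilde u(\phi_0)+\Delta\phi_0-|\nabla\phi_0|^2\big)z.
\end{gather*}
The function $q=\Delta\phi_0-|\nabla\phi_0|^2$ depends only on $x$, so the second equation is \eqref{R3}.

To the first equation we apply Lemma \ref{frame} again, now over $\TT^d$ with fiber $N$. By the choice of the $\phi_j$, the zeroth order linear terms add up to $\eps^{-1}(v,RU)$. Moreover $\mu_A\,\iota_U\dd\omega^A=-\sum_b(hU_\I)_b\,\omega^b$. After multiplication by $\eps$, the components along $\TT^d$ and along $N$ are \eqref{R1} and \eqref{R2}.
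\end{proof}

\section{An algebra of singular functions}\label{alg}
Fix $a=10^4$ and an integer $d>2a+404$. Until Section \ref{proofs} the singular time is $t=0$. The singular points form the finite set $\Sigma_0=\{x\in\TT^d:\sin x_i=0\text{ for all }i\}$.

The number $\eps_0$ depends on $I$ and $R$, and our $I$ and $R$ will depend on $\eps$. To avoid a circular choice we write $\eps=\sin x_0$ and carry along $x_0\in\TT$ as a parameter. All functions are defined for $x_0\in\TT$ and $(x,t)\in(\TT^d\times\R)\setminus(\Sigma_0\times\{0\})$. The symbol $\partial$ stands for any of $\partial_t,\partial_1,\dots,\partial_d$.

\subsection{Orders}
Let
\begin{gather*}
\theta=-\tanh t,\qquad\kappa=1/\cosh t,\qquad s_i=\kappa\sin x_i,\qquad c_i=\kappa\cos x_i\qquad(1\le i\le d),\\
\ell=(\theta^2+|s|^8)^{1/8},\qquad T=\theta/\ell^4,\qquad X=s/\ell.
\end{gather*}
Thus $\ell$ measures the distance to the singularity, and $T,X$ are similarity variables. We also need a phase $\varphi$ which is fast in time, and phases $\psi_1,\dots,\psi_d$ which are fast in space:
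\begin{gather*}
W=(\theta+\ii\ell^{50})^{-1},\qquad Z=\ell^{50}W,\qquad\varphi=\tfrac17\re W^7,\\
\psi_j=\ell^{-1000}s_j,\qquad\Gamma=d-1+(1-1000|X|^8)^2.
\end{gather*}

\begin{defn}
We use the following real algebras of functions, all with unit.
\begin{itemize}
\item $\CC$ consists of the trigonometric polynomials in $(x_0,x)$.
\item $\B_1$ is generated by $\theta,\kappa,s_i,c_i,\ell,T,X_i,\Gamma^{-1},\re Z,\im Z,\cos\varphi,\sin\varphi$.
\item $\B_2$ is generated by $\B_1$ and the $\cos\psi_j,\sin\psi_j$.
\item $\A$ is generated by $\CC$ and $\B_1$, and $\A'$ by $\CC$ and $\B_2$.
\end{itemize}
For $m\in\mathbb Z$ put $O_m=\ell^{-m}\A$ and $O'_m=\ell^{-m}\A'$. These sets increase with $m$, and their unions are $O_\infty$ and $O'_\infty$. A function is \emph{slow of order $m$} if it lies in $\ell^{-m}\CC[\theta,\kappa,\ell,T,X]$. For vectors and matrices these notions refer to the entries.
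\end{defn}

\begin{lemma}[Derivatives]\label{der}
\
\begin{itemize}
\item[(i)] On slow functions, $\partial_i$ raises the order by at most $1$ and preserves a factor $T^j$, and $\partial_t$ raises the order by at most $4$.
\item[(ii)] For $j\ge8$, $\partial_i(T^jO_m)\subset T^{j-8}O_{m+1}$ and $\partial_t(T^jO_m)\subset T^{j-8}O_{m+32}$.
\item[(iii)] $\partial O_m\subset O_{m+400}$, $\ \partial_iO'_m\subset O'_{m+1000}$ and $\partial_tO'_m\subset O'_{m+1003}$.
\item[(iv)] We have
\[
T^8\partial_i\varphi\in O_{-17},\qquad T\theta^8(1+\theta^2)\partial_t\varphi\in T+O_{-16},\qquad\ell^{2000}\textstyle\sum_j|\nabla\psi_j|^2\in\Gamma+O_{-2}.
\]
\item[(v)] $\partial\ell,\partial T\in\kappa^2O_\infty$, $\ \partial\psi_j\in\kappa O_\infty$ and $\partial\B_1\subset\kappa O_\infty$.
\item[(vi)] For $j=1,2$, $\partial$ preserves $\kappa^jO_\infty$, and $O_m\cap\kappa^jO_\infty=\kappa^jO_m$. The same holds with primes.
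\end{itemize}
\end{lemma}

\begin{proof}
Direct differentiation gives $\partial_t\theta=-\kappa^2$, $\partial_t\kappa=\theta\kappa$ and
\begin{gather}
\partial_i\log\ell=\ell^{-1}|X|^6X_ic_i,\qquad\partial_t\log\ell=-\tfrac14\kappa^2T\ell^{-4}+\theta|X|^8,\label{dl}\\
\partial T=\ell^{-4}\partial\theta-4T\,\partial\log\ell,\qquad\partial X=\ell^{-1}\partial s-X\,\partial\log\ell,\label{dT}\\
\partial Z=50(Z-\ii Z^2)\partial\log\ell-ZW\partial\theta,\qquad\partial\varphi=-\re\big[W^8(\partial\theta+50\ii\ell^{50}\partial\log\ell)\big].\label{dZ}
\end{gather}
The first two lines prove (i). Since $W=\ell^{-50}Z$, and $\psi_j$ is slow of order $999$, we get (iii). Next,
\[
\theta W=1-\ii Z,\qquad TW=\ell^{-4}(1-\ii Z),\qquad TZ=\ell^{46}(1-\ii Z),\qquad\kappa^2(1+\theta^2)=1-T^4\ell^{16}.
\]
Together with \eqref{dZ}, these give (ii) and the first two claims of (iv). The third follows from $\partial_i\psi_j=\ell^{-1000}c_i(\delta_{ij}-1000|X|^6X_iX_j)$ and $c_i^2=1-\theta^2-s_i^2\in1+O_{-2}$.

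Since $X_i=\kappa\ell^{-1}\sin x_i$, (v) can be read off from \eqref{dl}-\eqref{dZ}. The first claim of (vi) holds because $\partial_t\kappa=\theta\kappa$. For the second, let $f\in O_\infty$ and $\kappa^jf\in O_m$. Then
\[
f=\kappa^2f\,(1+\theta^2+\dots+\theta^{2r-2})+\theta^{2r}f,
\]
and both terms lie in $O_m$ when $r$ is large. The proof with primes is the same.
\end{proof}

\subsection{Sums of squares}
A \emph{character} of a real algebra is a unital homomorphism to $\R$. We use Schm\"udgen's Positivstellensatz for a compact set defined by polynomial equations.

\begin{thm}\cite[Corollary 3]{Schm}\label{schm}
Let $\B$ be a finitely generated commutative real algebra with unit, whose generators are bounded on the set of characters. Then an element of $\B$ which is strictly positive at every character is a finite sum of squares in $\B$.
\end{thm}

The theorem applies to $\B_1$ and to $\A$. Indeed, characters respect the relations
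\[
\theta^2+\kappa^2=1,\quad s_i^2+c_i^2=\kappa^2,\quad\ell^8=\theta^2+|s|^8,\quad T^2+|X|^8=1,\quad|Z|^2=-\im Z,
\]
as well as $\cos^2+\sin^2=1$, and they give $\Gamma$ a value at least $1$. Evaluation at a point is a character, so elements of $O'_m$ are bounded by a multiple of $\ell^{-m}$.

\begin{lemma}\label{sos}
\
\begin{itemize}
\item[(i)] Let $f\in\A$ be positive at every character which vanishes on $\ell$, and let $m\ge0$. Then $f+\Theta^2\ell^{2m}$ is a sum of squares in $\A$ for some constant $\Theta$.
\item[(ii)] For $i=1,2$ there is a vector $\bn_i$ with entries in $\B_i$ and $|\bn_i|=1$, such that each element of $\B_i$ is a real linear combination of the entries of $\bn_i^{\otimes j}$ for all large $j$. Moreover $|\nabla\bn_1|^2\in\kappa^2O_{800}$ and $|\nabla\bn_2|^2\in\kappa^2O_{2000}$.
\end{itemize}
\end{lemma}

\begin{proof}
The characters form a compact set, so $f+\Theta^2\ell^{2m}$ is positive on it for large $\Theta$. This gives (i).

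Let $f_1,f_2,\dots$ be the generators of $\B_1$. For large $\Theta$, Theorem \ref{schm} gives $\Theta^2-1-\sum f_j^2=\sum\tilde f_j^2$ with $\tilde f_j\in\B_1$. Take
\[
\bn_1=\Theta^{-1}(1,f,\tilde f),\qquad\bn_2=(d+1)^{-1/2}(\bn_1,\cos\psi_1,\sin\psi_1,\dots,\cos\psi_d,\sin\psi_d).
\]
The entries of $\bn_i$ span $1$ and the generators of $\B_i$, which proves the claim about tensor powers. The last claim follows from Lemma \ref{der}, since $(d+1)|\nabla\bn_2|^2=|\nabla\bn_1|^2+\sum|\nabla\psi_j|^2$.
\end{proof}

\section{Existence of a singular solution}\label{exist}
Put $\gamma=a/4=2500$.

\begin{prop}\label{bar}
There are $n,I,R$ and $\eps\in(0,\eps_0)$ as in Proposition \ref{red}, and a solution $(\bar v,\bar p,\bar U)$ of \eqref{R1}-\eqref{R2} with $z=0$ outside $\Sigma_0\times\{0\}$, such that
\begin{itemize}
\item[a)] $\bar v\in\kappa^4O_{17}$, $\bar p\in\eps^{-1}e^{-2t}O_{2a}$, $\bar U_\II=0$, and $\bar U^b=e^{-t-\chi_b(x)}y_b$ for $1\le b\le n$, where $\chi_b$ is analytic and $y_b\in O'_a$.
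\item[b)] $\bar U^1=e^{-t}\ell^{-a}$.
\item[c)] For $0<t\le1$, with $I\bar U=(\bar\mu_\I,\bar h)$,
\begin{gather*}
|\bar U|\le Ct^{-\gamma},\qquad|\nabla\bar\mu_\I|\le Ct^{-\gamma-1/2},\qquad|(\nabla I)\bar U|\le Ct^{1-\gamma},\\
|\bar v|\le Ct^{-4},\qquad|\nabla\bar v|+|\bar h|+|\nabla\bar h|\le Ct^{-1000}.
\end{gather*}
\end{itemize}
\end{prop}

The proof occupies this section. In Steps 1-4 we solve the system
\begin{align}
\sum_by_b^2\nabla\chi_b&=F,\qquad\text{where }F=\nabla P+e^{2t}(v+\eps\D v)\text{ and }\dv v=0,\label{M1}\\
\D y_b+(v\cdot\nabla\chi_b)y_b+(Ky)_b&=(Sy)_b.\label{M2}
\end{align}
Here $K\ge0$ is a symmetric matrix with entries in $\CC$, and $S$ is a skew matrix which is linear in $e^{-t}y$. In Step 5 we read off $I$ and $R$.

\medskip
\noindent{\bf Step 1: A flow which moves energy toward the singular points.}
Let $\xi_i=s_ic_i$, which is slow of order $-1$. With a constant $\lambda>0$ to be chosen, define
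\begin{gather*}
\Psi=\kappa^2T^{50}\ell^{-16}\xi,\qquad P_j=-\lambda T^{50}\ell^{12-2a}\xi_j,\\
v=\sum_{j=1}^d\Big(\be_j\dv(\Psi\cos j\varphi)-\partial_j(\Psi\cos j\varphi)\Big),\qquad P=\sum_{j=1}^dP_j\cos j\varphi.
\end{gather*}
Then $\dv v=0$. By Lemma \ref{der}(ii), $v\in T^{42}O_{16}$ and $\nabla P\in T^{42}O_{2a-12}$. Since $\xi_i=\kappa^2\sin x_i\cos x_i$, we also have $\kappa^{-4}v\in T^{42}O_{17}$, and hence $\kappa^{-4}\D v\in T^{26}O_{49}$. Now
\begin{equation}\label{kap}
\kappa=e^{-t}(1-\theta),
\end{equation}
so the field $F$ in \eqref{M1} satisfies
\begin{equation}\label{F}
F-\nabla P\in O_{49},\qquad F\in T^{26}O_{2a-12}\cap\kappa^2O_\infty.
\end{equation}

The fields $V_j=\be_j\dv\Psi-\partial_j\Psi$ are divergence free. The mean energy flux is $J=\frac12\sum_jP_jV_j$, and we compute it using
\[
\sum_j\xi_jV_j=\kappa^2T^{50}\ell^{-16}(\xi\dv\xi-\xi\cdot\nabla\xi).
\]
By \eqref{dl}-\eqref{dT}, modulo slow functions of order $-2$ we have
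\[
\kappa^2\equiv1,\qquad\partial_j\xi_i\equiv\delta_{ij},\qquad\xi\cdot\nabla\log\ell\equiv1-T^2,\qquad\xi\cdot\nabla T\equiv-4T(1-T^2).
\]
So $J=-\frac{d-1}2\lambda T^{100}\ell^{-2a-4}\xi$, up to a slow field of order $2a+1$.

The energy density we aim for is
\[
\HH_0=\ell^{-2a}\big(1+\tfrac12(1+T)^2\big)+2d\,\ell^{8-2a}.
\]
Using \eqref{dl}-\eqref{dT} once more, we find
\begin{equation}\label{mean}
-\partial_t\HH_0-\dv J\in\ell^{-2a-4}\Pi(T)+O_{2a+2},
\end{equation}
where
\[
\Pi(T)=(1-T^2)(1+T)-\tfrac a2T\big(1+\tfrac12(1+T)^2\big)+\tfrac{d-1}2\lambda T^{100}\big(d-(2a+404)(1-T^2)\big).
\]
The first two terms add up to $1$ at $T=0$. The last is positive for $0<|T|\le1$, because $d>2a+404$. We fix $\lambda$ so large that $\Pi>0$ on $[-1,1]$.

\medskip
\noindent{\bf Step 2: The main components and their surplus of energy.}
By Lemma \ref{der}(iv), the terms in $v$ and $\nabla P$ which contain $\nabla\varphi$ lie in $O_{-2}$ and $O_{2a-30}$, respectively. Expanding the products of cosines, we obtain
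\begin{equation}\label{osc}
v\cdot\nabla(\HH_0+P)\in\dv J+\sum_{j=1}^{2d}C_j\cos j\varphi+O_{2a}.
\end{equation}
Each $C_j$ is $T^{50}$ times a slow function of order $2a+17$, and it lies in $\kappa^2O_\infty$. We remove the oscillating sum with the corrector
\[
\HH_1=-\theta^8(1+\theta^2)\sum_jj^{-1}C_j\sin j\varphi\ \in\ T^{50}O_{2a-15}.
\]
Indeed, Lemma \ref{der}(i), (ii) and (iv) give
\begin{equation}\label{cor}
\partial_t\HH_1\in-\sum_jC_j\cos j\varphi+O_{2a+1},\qquad v\cdot\nabla\HH_1\in O_{2a+2}.
\end{equation}

Let $G=\HH_1-\frac14\ell^{2a-8}|F|^2$. By \eqref{F}, $G\in T^{50}O_{2a-15}\cap\kappa^2O_\infty$. The first three components of $y$ are
\[
y_1=\ell^{-a},\qquad y_2=\ell^{-a}(1+T),\qquad y_3=\ell^{-a}+\ell^aG,\qquad\chi_1=\chi_2=\chi_3=0.
\]
For the next $4d$ components, $\chi_b$ runs through the functions $\pm\frac12\sin x_i$ and $\pm\frac12\cos x_i$, and
\begin{equation}\label{warp}
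y_b=\ell^{4-a}+\ell^{a-4}F\cdot\nabla\chi_b\ \in\ O_{a-4}.
\end{equation}
We call these $4d+3$ functions the \emph{main} components. All later components have $\chi_b=0$.

The $\chi_b$ come in opposite pairs, and $\sum_b\nabla\chi_b\otimes\nabla\chi_b$ is half the identity. Therefore \eqref{M1} holds, and
\[
\HH:=\tfrac12\sum_{\rm main}y_b^2=\HH_0+\HH_1+\tfrac12\ell^{2a}G^2.
\]
Define the surplus
\[
\mathcal S=-\sum_{\rm main}y_b\D y_b-v\cdot F=-\D\HH-\sum_{\rm main}|\nabla y_b|^2-v\cdot F.
\]
Note that $\ell^{2a}G^2\in T^{100}O_{2a-30}$. By Lemma \ref{der}(i)-(ii) and \eqref{F}, each of
\[
\Delta\HH,\qquad|\nabla y_b|^2,\qquad(\partial_t+v\cdot\nabla)(\ell^{2a}G^2),\qquad v\cdot(F-\nabla P)
\]
lies in $O_{2a+2}$. So \eqref{mean}-\eqref{cor} give the first of the relations
\begin{equation}\label{surplus}
\mathcal S\in\ell^{-2a-4}\Pi(T)+O_{2a+2},\qquad\mathcal S\in\kappa^2O_\infty.
\end{equation}
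The second holds because $F$ and the main $\D y_b$ lie in $\kappa^2O_\infty$, by Lemma \ref{der}(v)-(vi).

\medskip
\noindent{\bf Step 3: Dissipating the surplus exactly.}
We add three kinds of components, and choose $K$, so that
\begin{equation}\label{balance}
y\cdot\D y+v\cdot F+y\cdot Ky=0.
\end{equation}

\emph{Towers.} Let $H\ge2$ be an integer, to be fixed in Step 4. Choose $\eta_0,\dots,\eta_H>0$ with $\sum\eta_j^2=\sum j\eta_j^2=1$; for this, take $\eta_2,\dots,\eta_H$ small and solve for $\eta_1$ and $\eta_0$. We add the entries of
\[
y^{(i,j)}=\eta_j\rho_i\bn_i^{\otimes j}\quad(i=1,2,\ \ 0\le j\le H),\qquad\rho_1=\ell^{500-a},\quad\rho_2=\ell^{1100-a}.
\]
Since $|\bn_i^{\otimes j}|=1$ and $|\nabla\bn_i^{\otimes j}|^2=j|\nabla\bn_i|^2$, their contribution to $y\cdot\D y$ is
\[
\mathcal T=\sum_{i=1}^2\big(\rho_i\D\rho_i+\rho_i^2|\nabla\bn_i|^2\big)\in\kappa^2O_{2a-200}.
\]
It is important that $\mathcal T$ does not depend on $H$.

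\emph{Spirals.} By \eqref{surplus} and Lemma \ref{der}(vi),
\[
\mathcal S-\mathcal T-\kappa^2\rho_1^2=\kappa^2\ell^{-2a-4}\sigma,\qquad\text{with }\sigma\in\A\text{ and }\kappa^2\sigma\in\Pi(T)+\ell\A.
\]
At a character vanishing on $\ell$ we have $\theta=0$, $\kappa^2=1$ and $|T|\le1$, so $\sigma$ is positive there. By Lemma \ref{der}(iv), $\ell^{2000}\sum|\nabla\psi_j|^2=\Gamma(1-\ell\sigma_1)$ with $\sigma_1\in\A$. Lemma \ref{sos}(i) gives a constant $\Theta_1$ and finitely many $\hat f_\nu\in\A$ with
\[
\sum_\nu\hat f_\nu^2=\sigma\Gamma^{-1}\sum_{i=0}^{1999}(\ell\sigma_1)^i+\Theta_1^2\ell^{2000}.
\]
Put $f_\nu=\kappa\ell^{998-a}\hat f_\nu$, and add the components $f_\nu\cos\psi_j$ and $f_\nu\sin\psi_j$ for all $\nu$ and $j$. They contribute
\[
\mathcal U=\sum_\nu f_\nu^2\sum_j|\nabla\psi_j|^2+d\sum_\nu f_\nu\D f_\nu\ \in\ \kappa^2\ell^{-2a-4}\sigma+\kappa^2O_{2a-1196},
\]
where we used $\D O_m\subset O_{m+800}$. Since $\rho_1^2=\ell^{1000-2a}$, it follows that
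\[
\mathcal S-\mathcal T-\mathcal U\in\kappa^2\rho_1^2(1+\ell\A).
\]

\emph{Reservoir.} By Lemma \ref{sos}(i) with $m=a-500$, there are a constant $\Theta$ and finitely many $r_\nu\in\kappa\rho_1\A$ such that
\[
\mathcal S-\mathcal T-\mathcal U+\Theta^2\kappa^2=\sum_\nu r_\nu^2.
\]
Add the two components $\Theta(1+\theta)$ and $\Theta\kappa$. Their squares add up to $2\Theta^2(1+\theta)$, so they contribute $-\Theta^2\kappa^2$. This completes the vector $y$, and we let $n$ be its length.

None of $f_\nu,r_\nu,\Theta$ depends on $H$. Write each $r_\nu/\rho_1$ as a finite sum of products of an element of $\CC$ and an element of $\B_1$. By Lemma \ref{sos}(ii), for large $H$ we have $r_\nu=l_\nu\cdot y$, where the entries of the vector $l_\nu$ lie in the real span of a finite subset of $\CC$ which does not depend on $H$. With $K=\sum_\nu l_\nu l_\nu^T$ we obtain \eqref{balance}.

For later use we record that, by Lemma \ref{der},
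\begin{equation}\label{ord}
y\in O'_a,\qquad\nabla y\in O'_{a+2},\qquad\D O'_m\subset O'_{m+2000}.
\end{equation}

\medskip
\noindent{\bf Step 4: The skew matrix.}
Let $Y$ be the vector on the left side of \eqref{M2}. We claim that there is a finite set $\mathcal E\subset\kappa O'_{2500}$, \emph{independent of $H$}, such that $Y=Sy$ for a skew matrix $S$ with entries in the real span of $\mathcal E$.

Call $y_*=y^{(1,0)}=\eta_0\rho_1$ the hub. By \eqref{M1} and \eqref{balance}, $y\cdot Y=0$. Since also $y\cdot Sy=0$ and $y_*>0$, it is enough to match all the components other than the hub. We do this term by term, using three kinds of skew matrices.
\begin{itemize}
\item[(1)] The entries $S_{b*}=-S_{*b}=f/y_*$ produce the function $f$ in the component $b$, and nothing else outside the hub.
\item[(2)] Let $f$ be a function and $j\ge1$. Take the block which sends the level $y^{(i,j-1)}$ to $f\,\bn_i\otimes y^{(i,j-1)}$ at level $j$, together with minus its transpose. This produces a positive constant times $fy^{(i,j)}$ at level $j$, and a constant times $fy^{(i,j-1)}$ at level $j-1$. We cancel the latter in the same way and continue down to level $0$, finishing with (1) if $i=2$. So $fy^{(i,j)}$ alone can be produced outside the hub, with entries which are constant multiples of those of $f\bn_i$ and of $f\rho_2/\rho_1$.
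\item[(3)] Let $r\in\{1,2\}$, let $\mathbf t=\bn_i^{\otimes r}$, and let $\mathbf g$ be a vector of the same length. Then
\[
\mathbf g=(\mathbf g\mathbf t^T-\mathbf t\mathbf g^T)\mathbf t+(\mathbf g\cdot\mathbf t)\mathbf t.
\]
Let this skew matrix act on $r$ of the tensor slots of a level, and use (2) with $f=\mathbf g\cdot\mathbf t$. This produces $y^{(i,j)}$ with those $r$ factors replaced by $\mathbf g$.
\end{itemize}
We use (1) for $Ky=\sum r_\nu l_\nu$. We also use it for $\D y_b+(v\cdot\nabla\chi_b)y_b$ when $y_b$ is a main, spiral or reservoir component. By the product rule, $\D y^{(i,j)}$ is the sum of $(\D\rho_i/\rho_i)y^{(i,j)}$, which is of type (2), and of terms of type (3) with
\[
\mathbf g=\D\bn_i-2\nabla\log\rho_i\cdot\nabla\bn_i\qquad\text{or}\qquad\mathbf g=-2\sum_m\partial_m\bn_i\otimes\partial_m\bn_i.
\]
Up to real linear combinations, the entries used form a finite list which does not depend on $H$. They lie in $\kappa O'_\infty$ by Lemma \ref{der}(v)-(vi), and in $O'_{2500}$ by \eqref{ord}. By Lemma \ref{der}(vi) the claim follows, and with it \eqref{M2}.

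By \eqref{kap}, there are finitely many $h_\nu\in\ell^{-2500}\B_2$, independent of $H$, such that
\begin{equation}\label{S}
S=e^{-t}\sum_\nu h_\nu S_\nu,
\end{equation}
where the $S_\nu$ are skew matrices with entries in $\CC$. The functions $\D h_\nu$, $\partial_ih_\nu$ and $v^ih_\nu$ lie in $O'_{4500}$. Since $a-1100\ge4500$, they lie in $\rho_2\A'$, and $h_\nu\in\rho_2\B_2$. By Lemma \ref{sos}(ii) we can now fix $H$ so large that
\begin{itemize}
\item each $h_\nu$ equals $L_\nu(y)$, where $L_\nu$ is a linear form with \emph{constant} coefficients which involves only the entries of $y^{(2,H)}$;
\item each of $\D h_\nu,\partial_ih_\nu,v^ih_\nu$ is a linear combination of the $y_b$ with coefficients in $\CC$.
\end{itemize}

\medskip
\noindent{\bf Step 5: The metric and the friction.}
We write $e^\chi$, $\Delta\chi$ and $|\nabla\chi|^2$ for the diagonal matrices with entries $e^{\chi_b}$, $\Delta\chi_b$ and $|\nabla\chi_b|^2$. Put
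\[
\bar v=v,\qquad\bar p=\eps^{-1}e^{-2t}P,\qquad\bar U=(e^{-t}e^{-\chi}y,\,0),\qquad\hat S_\nu=e^\chi S_\nu e^\chi,
\]
and
\[
I_{11}=e^{2\chi},\qquad I_{21}U_\I=\sum_\nu L_\nu(U_\I)\hat S_\nu,\qquad R_{11}=e^\chi\big(1-\Delta\chi-|\nabla\chi|^2+K\big)e^\chi.
\]
The matrix $R_{11}$ is positive definite, since $\Delta\chi_b+|\nabla\chi_b|^2\le\frac34$. With $R_{21}$ still to be chosen, let
\[
I=\begin{pmatrix}I_{11}&I_{21}^T\\I_{21}&1+I_{21}I_{11}^{-1}I_{21}^T\end{pmatrix},\qquad
R=\begin{pmatrix}R_{11}&R_{21}^T\\R_{21}&1+R_{21}R_{11}^{-1}R_{21}^T\end{pmatrix}.
\]
Both are positive definite, and $\det I=e^{2\sum\chi_b}=1$. We have $\bar\mu_\I=e^{-t}e^\chi y$, and by \eqref{S}, $\bar h=e^\chi Se^\chi$.

We check the equations. First, $\frac12\bar U\cdot(\nabla I)\bar U=e^{-2t}\sum y_b^2\nabla\chi_b$, so \eqref{R1} is \eqref{M1}. Next,
\[
\partial_i\big(e^{2\chi}\partial_i(e^{-\chi}y)\big)=e^\chi\big(\Delta y-(\Delta\chi+|\nabla\chi|^2)y\big),
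\]
so the first block of \eqref{R2} is \eqref{M2} multiplied by $e^{-t}e^\chi$. Since the $L_\nu$ have constant coefficients, the second block of \eqref{R2} reads
\[
e^{-t}\sum_\nu\Big((\D h_\nu-h_\nu)\hat S_\nu+(v^ih_\nu-\partial_ih_\nu)\,\partial_i\hat S_\nu\Big)+R_{21}\bar U_\I=0.
\]
By the choice of $H$, the first term is a linear function of $\bar U_\I$ whose coefficients are analytic in $(x_0,x)$ and independent of $t$. We define $R_{21}$ to be minus this linear function.

The matrices $I$ and $R$ are analytic on the compact set of all $(x_0,x)$. So a single $\eps_0$ in Proposition \ref{red} works for every $x_0$, and we now fix $x_0$ with $0<\sin x_0<\eps_0$.

Parts a) and b) hold by construction. For $0<t\le1$ and $m\ge0$, elements of $O'_m$ are bounded by $Ct^{-m/4}$, because $\ell\ge|\theta|^{1/4}$. So c) follows from \eqref{ord}, from $v\in T^{42}O_{16}$ and from $S\in O'_{2500}$. In the bound for $(\nabla I)\bar U$ we use that this vector involves only the components \eqref{warp} and the $h_\nu$. This proves Proposition \ref{bar}. \qed

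\section{Non-uniqueness}\label{nonu}
For $t>0$ we look for solutions of \eqref{R1}-\eqref{R3} of the form
\[
v=\bar v+v',\qquad p=\bar p+p',\qquad U=\bar U+U',\qquad IU'=\mu'=(\mu'_\I,h'),
\]
and we write $w=(v',\mu',z)$. In this section $\D$ is formed with the full velocity $v$. Since $\partial_i(I\partial_iU)=\Delta\mu-\partial_i((\partial_iI)U)$, the equations for $w$ are \eqref{R3}, $\dv v'=0$, and
\begin{align}
\eps(\D v'+\nabla p')&=-\eps v'\cdot\nabla\bar v-v'+U'\cdot(\nabla I)\bar U+\tfrac12U'\cdot(\nabla I)U',\label{P1}\\
\D\mu'&=-v'\cdot\nabla\bar\mu-\partial_i((\partial_iI)U')-RU'+\big(h'\bar U_\I+(\bar h+h')U'_\I-\eps\Lambda z^2\be_1,\ 0\big).\label{P2}
\end{align}
After the Leray projection this is a semilinear parabolic system on $\TT^d$, with smooth coefficients for $t>0$. We use its standard local theory \cite[Chapters 15 and 17]{Taylor}: smooth data have unique smooth solutions for a short time, and these depend continuously on the data.

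By Proposition \ref{bar} b), $z$ is amplified near $x=0$ at the rate $t^{-\gamma}$. We will see that the rate of growth of $(v',\mu')$ is at most $t^{1/4-\gamma}$. We choose a weight whose rate lies between the two:
\[
A(t)=t^{9/8-\gamma},\qquad B(t)=t^{-3\gamma/4},\qquad\Phi=\exp\big(3A(t)-B(t)|x|^2\big),\qquad\m(t)=\int_{\R^d}z\,\Phi\,\dd x.
\]
In the last integral $z$ is regarded as a periodic function on $\R^d$.

\begin{lemma}[A priori estimate]\label{apriori}
There are $t_0\in(0,1)$ and constants $C_j$ with the following property. Let $w$ be a smooth solution on $[\tau,t_1]\subset(0,t_0]$ with $w(\tau)=(0,0,z_0)$, where $z_0\ge0$ is a constant. Suppose $\m\le1$ on $[\tau,t_1]$. Then $\m$ is nondecreasing, and
\begin{equation}\label{flat}
\norm{w(t)}_{H^j}^2\le C_j\,\m(t)\,e^{-A(t)},\qquad\tau\le t\le t_1,\quad j\ge0.
\end{equation}
\end{lemma}

\begin{proof}
In Steps 1-3 we work on an interval starting at $\tau$ on which $\norm w_{L^\infty}\le1$. No constant depends on $\tau,t_1,z_0$ or $t_0$, and $t_0$ is decreased finitely many times.

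\medskip
\noindent{\bf Step 1: Growth of $z$.}
By the maximum principle, $z\ge0$. From \eqref{R3} and $\dv v=0$,
\[
\frac{\dd\m}{\dd t}=\int_{\R^d}z\Phi\Big(3\dot A-\dot B|x|^2-2Bv\cdot x+4B^2|x|^2-2dB+\Lambda U^1+q\Big)\dd x.
\]
We have $\dot B<0$ and $2Bv\cdot x\le B^2|x|^2+|v|^2$. So the bracket is at least
\[
\Lambda e^{-t}\ell^{-a}+3B^2|x|^2-Ct^{1/8-\gamma}.
\]
If $|x|\le t$, then $\ell^8\le2t^2$, and the first term is at least a constant times $t^{-\gamma}$. If $|x|\ge t$, the second term is at least $t^{2-3\gamma/2}$. Hence $\m$ is nondecreasing when $t_0$ is small. Also $\Phi\ge e^{2A}$ on $[-\pi,\pi]^d$ for small $t$, so
\begin{equation}\label{zL1}
\norm{z(t)}_{L^1(\TT^d)}\le\m(t)e^{-2A(t)}.
\end{equation}

\medskip
\noindent{\bf Step 2: A weighted energy estimate for the other unknowns.}
With $\norm\cdot$ the norm of $L^2(\TT^d)$, let
\[
\mathcal G=\norm{\mu'_\I}^2+t^{-3/2}\big(\norm{v'}^2+\norm{h'}^2\big).
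\]
We differentiate and use \eqref{P1}-\eqref{P2}. The weight decreases in time, and the transport and pressure terms drop out. We integrate the term $\partial_i((\partial_iI)U')$ by parts and absorb it in the dissipation, at the cost of $Ct^{-3/2}\norm{\mu'}^2$. By Proposition \ref{bar} c),
\begin{align*}
\frac1C\frac{\dd\mathcal G}{\dd t}\le{}&t^{-3/2}\norm{v'}\big(t^{-1000}\norm{v'}+t^{1-\gamma}\norm{\mu'}\big)\\
&+\norm{\mu'_\I}\big(t^{-\gamma-1/2}\norm{v'}+t^{-\gamma}\norm{h'}+t^{-1000}\norm{\mu'}+\norm{z^2}\big)\\
&+t^{-3/2}\norm{h'}\big(t^{-1000}\norm{v'}+\norm{\mu'}\big)+t^{-3/2}\norm{\mu'}^2.
\end{align*}
Now $\norm{v'},\norm{h'}\le t^{3/4}\mathcal G^{1/2}$, $\norm{\mu'}\le\mathcal G^{1/2}$ and $\norm{z^2}^2\le\norm z_{L^1}$. Therefore
\[
\frac{\dd\mathcal G}{\dd t}\le Ct^{1/4-\gamma}\mathcal G+\m e^{-2A}.
\]
For small $t_0$ we have $Ct^{1/4-\gamma}\le-2\dot A$, so $\frac\dd{\dd t}(e^{2A}\mathcal G)\le\m$. Since $\mathcal G(\tau)=0$ and $\m$ is nondecreasing, $\mathcal G\le\m e^{-2A}$. Together with \eqref{zL1} and $\m\le1$, this gives
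\begin{equation}\label{wL1}
\norm{w(t)}_{L^1}^2\le C\m(t)e^{-2A(t)}.
\end{equation}

\medskip
\noindent{\bf Step 3: Higher derivatives.}
Up to the Leray projection, the system has the form $\partial_tw-\Delta w=\mathcal N_0+\partial_i\mathcal N_i$. Here each $\mathcal N_i$ is a quadratic polynomial in $w$ without a constant term. By Lemma \ref{der}(iii), every derivative of its coefficients is bounded by a power of $1/t$. Since $\norm w_{L^\infty}\le1$, the product estimate in $H^j$ gives, for some exponent $N_j$,
\[
\frac\dd{\dd t}\norm w_{H^j}^2+\norm w_{H^{j+1}}^2\le C_jt^{-N_j}\norm w_{H^j}^2.
\]
We interpolate $H^j$ between $H^{j+1}$ and $L^1$, and use Young's inequality and \eqref{wL1}. For some $N'_j$ we get
\[
\frac\dd{\dd t}\norm w_{H^j}^2\le C_jt^{-N'_j}\norm w_{L^1}^2\le C_j\,\m\,e^{-A}.
\]
The right side is nondecreasing. Since $w(\tau)$ is constant, $\norm{w(\tau)}_{H^j}\le C\norm{w(\tau)}_{L^1}$. Integrating gives \eqref{flat}.

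\medskip
\noindent{\bf Step 4: Removing the assumption.}
Take $j>d/2$. For small $t_0$, \eqref{flat} implies $\norm w_{L^\infty}\le\frac12$. This bound holds at $t=\tau$ by \eqref{zL1}, which uses only $z\ge0$. By continuity, the assumption $\norm w_{L^\infty}\le1$ holds on all of $[\tau,t_1]$.
\end{proof}

\begin{prop}[Solutions which start from zero]\label{branch}
For every $\delta\in(0,1)$ there is a smooth solution $w^\delta$ on $(0,t_0]$ with
\begin{equation}\label{wd}
\m(t_0)=\delta,\qquad\Vert w^\delta(t)\Vert_{H^j}^2\le C_j\,\delta\,e^{-A(t)}\quad\text{for all }j.
\end{equation}
\end{prop}

\begin{proof}
Fix $\tau\in(0,t_0)$. Consider the set of $z_0\ge0$ for which the solution with $w(\tau)=(0,0,z_0)$ exists on $[\tau,t_0]$ and has $\m<\delta$ there. This set contains $0$, and it is open in $[0,\infty)$ by continuous dependence. It is bounded, because $\m(\tau)$ is a positive multiple of $z_0$. So its supremum $z_*$ does not belong to it.

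Let $z_0\to z_*$ within the set. By Lemma \ref{apriori} and the equations, all derivatives of these solutions are uniformly bounded. They therefore converge to the solution with $z_0=z_*$, which exists on $[\tau,t_0]$ and has $\m$ nondecreasing with $\m(t_0)\le\delta$. Since $z_*$ is not in the set, $\m(t_0)=\delta$.

So for each $\tau$ there is a solution on $[\tau,t_0]$ which satisfies \eqref{wd}. We let $\tau\to0$ and apply the Arzel\`a-Ascoli theorem on compact subsets of $\TT^d\times(0,t_0]$.
\end{proof}

\section{Proofs of the main results}\label{proofs}

\subsection{Proof of Theorem \ref{main}}
Choose $d>k(2a+2006k)$. Let $M$ be given by Propositions \ref{bar} and \ref{red}, let $\Sigma$ be the preimage of $\Sigma_0$, and let $\bar u=\bar v^i\partial_i+\bar U^AE_A$. We work on $t\ge-1$ with $u_0=\bar u(-1)$, and translate time by $1$ at the end. The pair $(\bar u,\bar p)$ is real analytic and solves \eqref{NS} outside $\Sigma\times\{0\}$.

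By Proposition \ref{bar} a) and Lemma \ref{der}(iii), on bounded time intervals the space-time derivatives of $\bar u$ and $\bar p$ of order at most $2k$ are bounded by
\[
C\ell^{-2a-2006k}\le C\operatorname{dist}(x,\Sigma_0)^{-2a-2006k}.
\]
This function lies in $L^k(M)$ by the choice of $d$. By dominated convergence, these derivatives are continuous in $t$ with values in $L^k(M)$. The identities which make them weak derivatives hold for $t\ne0$, and extend to $t=0$ by continuity. So $\bar u,\bar p\in C^k([-1,\infty);W^{k,k})$. As $k\ge4$, \eqref{NS} holds in $L^2(M)$ at every time. We set $(u^0,p^0)=(\bar u,\bar p)$.

For $0<\delta<1$, take $w^\delta$ from Proposition \ref{branch}, and normalize $p'$ to have mean zero. By \eqref{wd} and the equations, all space-time derivatives of $w^\delta$ and $p'$ vanish faster than any power of $t$ as $t\to0$. So their extensions by zero to $t\le0$ are smooth. Let
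\[
u^\delta=\bar u+v'^i\partial_i+U'^AE_A+zE,\qquad p^\delta=\bar p+p'.
\]
This pair satisfies a) and b) on $[-1,t_0]$.

Next we continue it for all time. Fix $j>\frac12\dim M+1$. By the local theory of \eqref{NS} on a closed manifold \cite[Chapter 17]{Taylor}, there are $r,C>0$ such that a solution with $\norm{u(t)}_{H^j}\le r$ extends to time $t+1$, with $\norm{u(t+1)}_{H^{j+1}}\le C$. The $L^2$ norm does not increase. If it is small enough, interpolation gives $\norm{u(t+1)}_{H^j}\le r$ again. Thus solutions which are small in $H^j$ at some time are smooth from then on.

By Proposition \ref{bar} a), $\bar u(t)\to0$ in $H^j$ as $t\to\infty$. By \eqref{wd}, $u^\delta(t_0)\to\bar u(t_0)$ in $H^j$ as $\delta\to0$. Continuous dependence now gives $\delta_0>0$ such that, for $0<\delta<\delta_0$, $u^\delta$ extends smoothly to all $t\ge t_0$. We define $u^{-\delta}$ as the image of $u^\delta$ under the isometry of Proposition \ref{red}. This isometry preserves $\bar u$, so d) holds.

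All the $u^\delta$ equal $\bar u$ for $t\le0$. They are different at $t_0$, where $\m(t_0)=\delta$. If two of them agreed at some time in $(0,t_0]$, they would agree at $t_0$ by the uniqueness of smooth solutions. This proves c). \qed

\subsection{Conservation of energy: proof of Corollary \ref{energy}}
By a), $u^\delta,p^\delta\in C^1([0,\infty);W^{2,4}(M))$. So every term of \eqref{NS} is continuous in time with values in $L^2$, and we may take the pointwise inner product of the equation with $u^\delta$. The product rule in Sobolev spaces gives \eqref{LE}, in which the flux is continuous in time with values in $W^{1,1}(M)$. Integrating over $M\times[0,t]$ gives \eqref{EI} with equality. \qed

\appendix
\section{Computations in a frame}\label{app}
Let $(M',g')$ be a Riemannian manifold, and let $N$ be a torus or the nilmanifold of Section \ref{geom}. In both cases $N$ has a frame $E_A$ with constant structure coefficients, and the $E_A$ preserve the volume form $\bigwedge\omega^A$ of the dual coframe. Let $I$ be a positive definite matrix function on $M'$ with constant determinant, and equip $M'\times N$ with the metric
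\[
g=g'+I_{AB}\,\omega^A\omega^B.
\]
Products of $1$-forms written without a wedge are symmetric products.

\begin{lemma}\label{frame}
Let $u=v+U^AE_A$, where $v$ is a vector field on $M'$ and the $U^A$ are functions on $M'$. Put $\mu=IU$. Then $\dv u=\dv v$, and as $1$-forms
\begin{align}
\nabla_uu&=\nabla_vv-\tfrac12U\cdot(\dd I)U+v(\mu_A)\,\omega^A+\mu_A\,\iota_U\dd\omega^A,\label{A1}\\
2\Def^*\Def u&=2\Def^*\Def v-\dv(I\nabla U)_A\,\omega^A+Q_I(u,\cdot).\label{A2}
\end{align}
The differential operators on the right are those of $M'$, and $Q_I$ is the pointwise quadratic form
\[
Q_I(u,u)=\tfrac12\big|v(I_{AB})\,\omega^A\omega^B+2I_{AB}\,(\iota_U\dd\omega^A)\,\omega^B\big|_g^2.
\]
\end{lemma}

\begin{proof}
The volume form of $g$ is a constant multiple of the product of that of $g'$ with $\bigwedge\omega^A$. This gives $\dv u=\dv v$.

The $1$-form of $u$ is $u^\flat=v^\flat+\mu_A\omega^A$, and $\nabla_uu=\iota_u\dd u^\flat+\frac12\dd|u|^2$. We have
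\[
\iota_u\dd u^\flat=\iota_v\dd v^\flat+v(\mu_A)\omega^A-U^A\dd\mu_A+\mu_A\iota_U\dd\omega^A,
\]
and $\frac12\dd(U\cdot\mu)-U\cdot\dd\mu=-\frac12U\cdot(\dd I)U$. This proves \eqref{A1}.

Since $\mathcal L_u\omega^A=\dd U^A+\iota_U\dd\omega^A$,
\[
\mathcal L_ug=\mathcal L_vg'+2I_{AB}\,\dd U^A\omega^B+\Big(v(I_{AB})\omega^A\omega^B+2I_{AB}(\iota_U\dd\omega^A)\omega^B\Big).
\]
The three terms are mutually orthogonal, so
\[
2|\Def u|^2=2|\Def v|^2+I_{AB}\,g'(\nabla U^A,\nabla U^B)+Q_I(u,u).
\]
The structure coefficients are constant, and the coefficients of $g$ and $u$ depend only on the point of $M'$. Hence the same is true of the coefficients of $\Def^*\Def u$. That field is therefore determined by testing against fields of the same form as $u$ which are compactly supported in $M'$. Polarizing the last identity and integrating by parts on $M'$ gives \eqref{A2}.
\end{proof}

\begin{thebibliography}{99}

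\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo. Non-uniqueness of Leray solutions of the forced Navier-Stokes equations. \emph{Ann. of Math. (2)}, 196:415--455, 2022.

\bibitem{AZRS} V. I. Arnold, Ya. B. Zeldovich, A. A. Ruzmaikin and D. D. Sokolov. A magnetic field in a stationary flow with stretching in Riemannian space. \emph{Sov. Phys. JETP}, 54:1083--1086, 1981.

\bibitem{BV} T. Buckmaster and V. Vicol. Nonuniqueness of weak solutions to the Navier-Stokes equation. \emph{Ann. of Math. (2)}, 189:101--144, 2019.

\bibitem{CIJP} M. Cadiot, A. Ionescu, H. Jia and S. Palasek. On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier-Stokes equations, II. arXiv:2611.27984.

\bibitem{CC13} C. H. Chan and M. Czubak. Non-uniqueness of the Leray-Hopf solutions in the hyperbolic setting. \emph{Dyn. Partial Differ. Equ.}, 10:43--77, 2013.

\bibitem{CC16} C. H. Chan and M. Czubak. Remarks on the weak formulation of the Navier-Stokes equations on the 2D hyperbolic space. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 33:655--698, 2016.

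\bibitem{CDP} A. Cheskidov, M. Dai and S. Palasek. Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier-Stokes equations. arXiv:2511.09556.

\bibitem{EM} D. G. Ebin and J. Marsden. Groups of diffeomorphisms and the motion of an incompressible fluid. \emph{Ann. of Math. (2)}, 92:102--163, 1970.

\bibitem{GYSHA} R. J. George, C. Yang, P. Song, T. Y. Hou and A. Anandkumar. Formalizing Leray-Hopf nonuniqueness for the unforced Navier-Stokes equations. arXiv:2612.04720.

\bibitem{Hopf} E. Hopf. \"Uber die Anfangswertaufgabe f\"ur die hydrodynamischen Grundgleichungen. \emph{Math. Nachr.}, 4:213--231, 1951.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang. A viscous cascade construction of nonunique Leray-Hopf solutions to the unforced 3D Navier-Stokes equations. arXiv:2611.06117.

\bibitem{HWY} T. Y. Hou, Y. Wang and C. Yang. Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation. arXiv:2509.25116.

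\bibitem{JS} H. Jia and V. \v Sver\'ak. Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space? \emph{J. Funct. Anal.}, 268:3734--3766, 2015.

\bibitem{KM} B. Khesin and G. Misio\l ek. The Euler and Navier-Stokes equations on the hyperbolic plane. \emph{Proc. Natl. Acad. Sci. USA}, 109:18324--18326, 2012.

\bibitem{Leray} J. Leray. Sur le mouvement d'un liquide visqueux emplissant l'espace. \emph{Acta Math.}, 63:193--248, 1934.

\bibitem{Lichtenfelz} L. Lichtenfelz. Nonuniqueness of solutions of the Navier-Stokes equations on negatively curved Riemannian manifolds. arXiv:1502.06269.

\bibitem{Nash54} J. Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math. (2)}, 60:383--396, 1954.

\bibitem{Nash56} J. Nash. The imbedding problem for Riemannian manifolds. \emph{Ann. of Math. (2)}, 63:20--63, 1956.

\bibitem{Nash66} J. Nash. Analyticity of the solutions of implicit function problems with analytic data. \emph{Ann. of Math. (2)}, 84:345--355, 1966.

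\bibitem{OpenAI} OpenAI. Finite time blowup for Navier-Stokes. Manuscript, September 2026.

\bibitem{Pierfelice} V. Pierfelice. The incompressible Navier-Stokes equations on non-compact manifolds. arXiv:1406.1644.

\bibitem{Schm} K. Schm\"udgen. The $K$-moment problem for compact semi-algebraic sets. \emph{Math. Ann.}, 289:203--206, 1991.

\bibitem{Serrin} J. Serrin. The initial value problem for the Navier-Stokes equations. In \emph{Nonlinear Problems}, pages 69--98. Univ. of Wisconsin Press, 1963.

\bibitem{Tao} T. Tao. On the universality of the incompressible Euler equation on compact manifolds. \emph{Discrete Contin. Dyn. Syst.}, 38:1553--1565, 2018.

\bibitem{Taylor} M. E. Taylor. \emph{Partial differential equations III. Nonlinear equations}. Springer, second edition, 2011.

\bibitem{Vishik} M. Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II. arXiv:1805.09426 and arXiv:1805.09440.

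\end{thebibliography}
\end{document}
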